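\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{THEOREM}{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\overline{\mathbb{F}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\APP}{\mathsf{APP}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pow}{\Sigma\!\wedge\!\Sigma}
\newcommand{\powd}{\Sigma\!\wedge\!\Sigma\Pi^{[\delta]}}

\title{Polynomial-Time Reconstruction Algorithms for\\ Sums of Powers of Low-Degree Polynomials}
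\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give worst-case black-box reconstruction algorithms, running in randomized polynomial time, for classes of depth-$4$ circuits whose top fan-in is \emph{unbounded}. The algorithms output a general arithmetic circuit, and they work in characteristic zero or in characteristic larger than the degree. For every constant $\delta$ we learn the following classes.
\begin{enumerate}
\item \emph{Sums of powers of degree-$\delta$ polynomials ($\powd$ circuits).} A sum of $k$ such powers, of degree $d$ in $n$ variables, is learned in time $(knd)^{O(\delta\log^2 (2\delta))}$. No assumption is made on the summands or on the exponents.
\item \emph{Depth-$4$ circuits of bottom fan-in $\delta$} whose upper product gates have logarithmic fan-in or, in characteristic zero, bounded algebraic rank.
\item \emph{All polynomials whose affine projections of partials are as small as those of a small $\powd$ circuit.} Thus the measure behind a lower bound for this model also yields a worst-case learning algorithm.
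\end{enumerate}
Even for sums of powers of quadratics, earlier polynomial-time algorithms needed non-degenerate inputs, bounded top fan-in, or exponents that are either bounded or at least of order $k^4$.
\end{abstract}

\section{Introduction}

In the \emph{reconstruction} problem we may evaluate an unknown polynomial at points of our choice. We are promised that it has a small arithmetic circuit of a given type, and we must find a small circuit for it. Depth reduction \cite{AV08,Tav15} shows that circuits of depth $4$ already capture much of the difficulty of this problem, so most work concerns subclasses of depth-$3$ and depth-$4$ circuits.

Two kinds of restriction account for most known algorithms. The first bounds the top fan-in $k$. For constant $k$, Bhargava, Saraf and Volkovich \cite{BSV21} learn sums of $k$ powers of linear forms, rank-$k$ tensors and multilinear depth-$3$ circuits in polynomial time. The second allows large $k$ but requires the circuit to be random or non-degenerate \cite{KS19,GKS20,BHKX22}. The classical result that needs neither restriction is the learning of polynomials with few linearly independent partial derivatives \cite{BBBKV00,KS06}. It covers sums of powers of linear forms, but it does not cover even a single power of a quadratic form. In this paper we remove both restrictions for powers of polynomials of any constant degree.

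\paragraph{The circuit classes.}
A $\powd(k)$ circuit of degree $d$ is an expression
\begin{equation}\label{eq:model}
f=c_1q_1^{e_1}+\cdots+c_kq_k^{e_k},\qquad c_i\in\F,\quad q_i\in\F[x_1,\dots,x_n],\quad 1\le\deg q_i\le\delta,\quad e_i\deg q_i\le d .
\end{equation}
The $q_i$ need not be homogeneous and the exponents may differ. For $\delta=1$ these are the $\pow(k)$ circuits. A $\Sigma\Pi^{[t]}\Sigma\Pi^{[\delta]}(k)$ circuit is a sum of $k$ products, each of at most $t$ polynomials of degree at most $\delta$.

\paragraph{Proper and improper learning.}
An algorithm is \emph{proper} if its output lies in the promised class. Our algorithms are improper, like those of \cite{BBBKV00,KS06}: they return a division-free circuit that computes $f$ exactly, but they do not return the $q_i$. When $k$ is unbounded, finding a representation \eqref{eq:model} with the least $k$ is NP-hard already for $\delta=1$ and $d=3$ \cite{Has90,Shi16}.

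\subsection{From Symmetric Tensors to Sums of Powers}

A $\pow(k)$ circuit for a form is a decomposition of a symmetric tensor into $k$ rank-one terms. The next case, $\delta=2$, arises as the moment problem for mixtures of centered Gaussians \cite{GKS20}. It behaves very differently. A power of a linear form has one derivative of each order, up to scaling. In contrast, $(x_1^2+\cdots+x_n^2)^e$ has at least $\binom ne$ independent derivatives of order $e$.

Garg, Kayal and Saha \cite{GKS20} learn \eqref{eq:model} in the non-degenerate case. Kaplan, Shpilka and Tal \cite{ST26,KST26} learn it in the worst case when the exponents are equal and larger than $(k+1)^4\delta$. In both settings the representation is unique, and the algorithms rely on this. In general there may be infinitely many representations, and the summands may satisfy many algebraic relations. We show that this is no obstacle to learning $f$.

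\begin{THEOREM}[Informal]
For every constant $\delta$, a polynomial computed by a $\powd(k)$ circuit can be reconstructed from black-box access in randomized time $\poly(k,n,d)$.
\end{THEOREM}

\subsection{Learning from Lower Bounds}

Exponential lower bounds for \eqref{eq:model} were proved by Kayal using shifted partial derivatives \cite{Kay12}. Garg, Kayal and Saha \cite{GKS20} gave another proof, using \emph{affine projections of partials}. We use the following version of their measure.

\begin{definition}\label{def:app}
Let $\APP_f(m,j)$ be the maximum, over all affine maps $\lambda:\cF^m\to\cF^n$, of
\[
\dim\spn\{(\partial^\alpha f)\circ\lambda\;:\;|\alpha|=j\}.
\]
We say that $f$ has \emph{$(s,\delta)$-bounded projected partials} if $\APP_f(m,j)\le s\binom{m+\delta j}{m}$ for all $m,j\ge0$.
\end{definition}

A small $\powd$ circuit forces such a bound, which is how the lower bound is proved. For the ordinary partial derivative measure, smallness of the measure is by itself enough for learning \cite{KS06}. We prove the same for projected partials.

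\begin{THEOREM}[Informal]
For every constant $\delta$, any polynomial with $(s,\delta)$-bounded projected partials can be reconstructed from black-box access in randomized time $\poly(s,n,d)$.
\end{THEOREM}

\subsection{Our results}

Throughout, $f\in\F[x_1,\dots,x_n]$ has degree at most $d$, and $\mathrm{char}\,\F$ is $0$ or larger than $d$. The numerical parameters are positive integers given to the algorithm, $n\geq 2$, and logarithms are to base $2$. To \emph{reconstruct} $f$ means to output, with probability at least $0.9$, a division-free arithmetic circuit computing $f$.

Running times count field operations and queries, and all queries are non-adaptive. Over $\Q$, the bit complexity is polynomial in the stated time and in the length of the longest answer of the black box. If $\F$ is a small finite field, we make the usual assumption that we may work and query in an extension field.

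\begin{theorem}[Learning sums of powers]\label{thm:powers}
A polynomial computed by a $\powd(k)$ circuit of degree $d$ can be reconstructed in time $(knd)^{O(\delta\log^2(2\delta))}$.
\end{theorem}

Up to the factor $\log^2(2\delta)$, this exponent matches that of the non-degenerate algorithm of \cite{GKS20}. An exponent $o(\delta)$ would give nontrivial reconstruction of \emph{general} circuits; see Remark~\ref{rem:exponent}. Theorem~\ref{thm:powers} is a special case of a result about the following class.

\begin{definition}\label{def:closed}
A polynomial is \emph{$(s,\delta)$-closed} if it lies in a space $V\subseteq\F[x]$ of dimension at most $s$ such that, for every $\varphi\in V$ and every $i$,
\[
\partial\varphi/\partial x_i\in\spn\{p\psi\;:\;\psi\in V,\ \deg p\le\delta\}.
\]
\end{definition}

With constant coefficients $p$, this would be the class of \cite{KS06}. The space $V$ is not given to the algorithm.

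\begin{theorem}[Learning closed polynomials]\label{thm:closed}
An $(s,\delta)$-closed polynomial can be reconstructed in time $(snd)^{O(\delta\log^2(2\delta))}$.
\end{theorem}

With a larger exponent, the bound on the measure alone suffices.

\begin{theorem}[Learning from projected partials]\label{thm:measure}
A polynomial with $(s,\delta)$-bounded projected partials can be reconstructed in time $(snd)^{O(\delta^2\log(2\delta))}$.
\end{theorem}

\begin{corollary}[Other depth-$4$ circuits]\label{cor:depth4}
Each of the following polynomials can be reconstructed in time $(snd)^{O(\delta\log^2(2\delta))}$.
\begin{enumerate}
\item $f=\Gamma(q_1,\dots,q_t)$, where $\deg q_i\le\delta$ and the partial derivatives of all orders of $\Gamma$ span a space of dimension at most $s$.
\item $f$ computed by a $\Sigma\Pi^{[t]}\Sigma\Pi^{[\delta]}(k)$ circuit, with $s=k2^t$.
\item In characteristic zero, $f=T_1+\cdots+T_k$, where each $T_i$ has degree at most $d$ and is a product of polynomials of degree at most $\delta$ whose algebraic rank is at most $\tau$. Here $s=k(\delta d+1)\binom{d+\tau}{\tau}$.
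\end{enumerate}
\end{corollary}

Item 2 includes the following tensor problem. Suppose that an order-$d$ tensor of side $n$ is a sum of $k$ outer products of tensors of order at most $\delta$, where each summand may group the modes differently. For constant $\delta$, we find a circuit for its multilinear form from rank-one measurements in time $\poly(k,n,2^d)$. Item 3 is the bounded-bottom-degree case of the circuits of locally low algebraic rank studied by Kumar and Saraf \cite{KuS17}.

\paragraph{Deterministic vs.\ randomized algorithms.}
We do not derandomize these results. A deterministic version of Theorem~\ref{thm:powers} would give polynomial-size hitting sets for $\powd$ circuits. Forbes \cite{For15} gives hitting sets of quasi-polynomial size for this class.

\subsection{Related/Previous Work}

For $\delta=1$, the proper algorithms of \cite{BSV21} were made fixed-parameter tractable in $k$ by Peleg, Shpilka and Volk \cite{PSV24}. Bhargava and Shringi \cite{BS25} decompose rank-$k$ tensors in time $2^{k^{O(1)}}\poly(n,d)$. Depth-$3$ circuits of constant top fan-in can be learned in quasi-polynomial time \cite{SSV25}. Those results are incomparable with ours.

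For $\delta\ge2$, the algorithm of \cite{GKS20} was followed by noise-tolerant algorithms for generic and smoothed inputs \cite{BHKX22,CGKMS24}. The closest worst-case result is that of Kaplan, Shpilka and Tal \cite{KST26}, which subsumes \cite{ST26}. For a common exponent $e>(k+1)^4\delta$, their algorithm is deterministic and proper, and it also handles sparse $q_i$ of high degree. For smaller $e$ they use sparse interpolation, whose cost has $e$ in the exponent. A companion paper by Bhat, Dutta, Kaplan, Shpilka and Shringi, described in \cite{KST26}, gives an improper algorithm for arbitrary exponents. It uses an annihilating differential operator to recover $f$ from its first few Taylor coefficients, and the exponent of its running time depends on $k$. To our knowledge, no worst-case algorithm polynomial in $k$ for all exponents was known, even for $\delta=2$.

\paragraph{Sources of the techniques.}
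The measure, and its upper bound for \eqref{eq:model}, are from \cite{GKS20}. Completing a Hankel matrix without raising its rank is the \emph{flat extension} idea of Curto and Fialkow \cite{CF96}, used for tensor decomposition in \cite{BCMT10}. Computing Taylor components one at a time from an algebraic relation is familiar from factoring \cite{KT90} and from the generator of Guo, Kumar, Saptharishi and Solomon \cite{GKSS22}. Keeping only a spanning set of the intermediate polynomials is as in \cite{BBBKV00,KS06}. Divisions are removed by Strassen's method \cite{Str73}. What is new here is the recurrence of Section~\ref{sec:recurrence} and the choice of growing subspaces in Section~\ref{sec:algorithm}, which keeps every level of that recurrence polynomially small.

\section{Proof Overview}

We never try to separate the summands of $f$. Instead we learn the \emph{Taylor components} $f_{v,r}(x)$, the degree-$r$ parts of $f(v+x)$, for many points $v$ and in order of increasing $r$. Let $N$ bound $s$, $n$ and $d$. For this overview, take $\delta$ constant and $r\le\log N$.

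\paragraph{Computing one Taylor component from lower ones.}
Pick random directions $h_1,\dots,h_M$, and treat the input $x$ as one more direction. Arrange the order-$r$ directional derivatives of $f$ at $v$ in a Hankel matrix. A row is a derivative of order $j\approx r/(4\delta)$ in the directions $x,h_1,\dots,h_M$. A column is a derivative of order $r-j$ in the directions $x,h_1,\dots,h_m$, where $m\le M$.

The matrix has about $M^j$ rows and $m^{r-j}$ columns. The bound on projected partials says that its rank is at most about $s\,m^{\delta j}$. So for suitable $m,M=N^{O(1/r)}$, the matrix has polynomial size, and both its rows and its columns are linearly dependent.

Exactly one entry uses the direction $x$ alone, and it equals $r!\,f_{v,r}(x)$. All other entries have degree less than $r$ in $x$. We show that, for generic directions, deleting the row and the column of this entry does not lower the rank. The entry is therefore a rational function of the others. Only an \emph{upper} bound on the rank is used, which is why no non-degeneracy assumption is needed.

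\paragraph{Keeping the recursion small.}
Unfolding this recurrence would branch polynomially at every level. To avoid this, we take all directions from one random sequence $h_1,h_2,\dots$, and at degree $r$ we use only the first $N^{O(1/r)}$ of them. The points $v$ needed at degree $r$ then lie in an affine subspace of dimension $N^{O(1/r)}$.

The span of the $f_{v,r}$ over this subspace is again measured by projected partials. Its dimension is about $s\,(N^{O(1/r)})^{\delta r}=\poly(N)$. In other words, the subspace grows as $r$ falls, and the two effects cancel. So at each degree we compute only a polynomial-size spanning set. Every other polynomial needed at that degree is a linear combination of this set, and we find the coefficients from black-box evaluations.

\paragraph{Improving the exponent.}
The argument so far gives an exponent of about $\delta^2$. However, a direction that is first used at degree $r$ can be differentiated at most $r$ times. For closed polynomials, recording this fact for the $O(\log(2\delta))$ most recent scales of $r$ brings the exponent down to $O(\delta\log^2(2\delta))$.

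\section{Notations and Preliminaries}

For a vector $w$, write $D_w=\sum_iw_i\,\partial/\partial x_i$. For a tuple of vectors $w=(w_0,\dots,w_M)$ and $\alpha\in\N^{M+1}$, write $D_w^\alpha=\prod_iD_{w_i}^{\alpha_i}$. Directions are constants for the purpose of differentiation, even when their entries are indeterminates. The component of degree $r$ in $x$ of $f(v+x)$ is denoted $f_{v,r}(x)$. For $r\le d$ we have
\begin{equation}\label{eq:taylor}
f_{v,r}(x)=\frac1{r!}(D_x^rf)(v)=\sum_{|\alpha|=r}\frac{(\partial^\alpha f)(v)}{\alpha!}\,x^\alpha .
\end{equation}

Let $B(a,b)=\binom{a+b}{a}=\prod_{i=1}^b(1+a/i)$. This counts the monomials of degree at most $b$ in $a$ variables, and also those of degree exactly $b$ in $a+1$ variables. It is symmetric and non-decreasing in each argument. For $a\ge1$ it satisfies
\begin{equation}\label{eq:binom}
(1+b/a)^a\le B(a,b)\le\bigl(3(1+b/a)\bigr)^a,\qquad B(a,b+b')\le B(a,b)\,B(a,b').
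\end{equation}

\subsection{Algebraic Tool Kit}

We use three standard facts.
\begin{itemize}
\item A nonzero polynomial of degree at most $e$ vanishes at a random point with coordinates in $S\subseteq\F$ with probability at most $e/|S|$ \cite{Sch80,Zip79}.
\item For $r\le d$, a polynomial of degree at most $r$ in $M$ variables can be interpolated from its values at the $B(M,r)$ points $z\in\N^M$ with $|z|\le r$.
\item Given a circuit, one can construct in polynomial time a circuit, larger by a factor $O(d^2)$, for the sum of its homogeneous components of degree at most $d$ \cite{Str73}.
\end{itemize}

\subsection{Closed Polynomials}

\begin{lemma}\label{lem:closed}
Let $f$ be $(s,\delta)$-closed, and let $\varphi_1,\dots,\varphi_s$ span the space $V$ of Definition~\ref{def:closed}. Then for every $\alpha$,
\begin{equation}\label{eq:closed}
\partial^\alpha f=\sum_{i=1}^sp_{\alpha,i}\,\varphi_i\qquad\text{with }\deg p_{\alpha,i}\le\delta|\alpha| .
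\end{equation}
In particular, $f$ has $(s,\delta)$-bounded projected partials.
\end{lemma}

\begin{proof}
Equation \eqref{eq:closed} follows from the product rule by induction on $|\alpha|$. Let $\lambda$ be an affine map from $\cF^m$, and let $|\alpha|=j$. Then $(\partial^\alpha f)\circ\lambda$ lies in the span of the polynomials $z^\theta\cdot(\varphi_i\circ\lambda)$ with $\theta\in\N^m$ and $|\theta|\le\delta j$. There are at most $sB(m,\delta j)$ of these.
\end{proof}

\section{A Recurrence for the Taylor Components}\label{sec:recurrence}

In this section and the next, $f$ has $(s,\delta)$-bounded projected partials. If $d<4\delta$, dense interpolation takes time $n^{O(\delta)}$, so we assume $d\ge4\delta$. Let $N=2^\ell$ be the least power of two with $N\ge\max\{s,n,d\}$, and put
\[
Q=N^{8\delta(1+64\lceil\log(36\delta)\rceil)}=N^{O(\delta\log(2\delta))}.
\]

\subsection{Choosing the shape of the matrix}

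\begin{lemma}\label{lem:parameters}
For each $r$ with $4\delta\le r\le d$ we can compute integers $m,M,j$ with $1\le m\le M$ and $1\le j\le r/(4\delta)$ such that
\[
N^2B(m,\delta j)<\min\{B(M,j),\,B(m,r-j)\}\qquad\text{and}\qquad B(M,r)\le Q .
\]
\end{lemma}

\begin{proof}
Let $T=r/\ell$ and $T_0=(36\delta)^4$.

\medskip\noindent\emph{Case 1: $T\le T_0$.}
Let $j=\lfloor r/(4\delta)\rfloor$, so that $r\le8\delta j$ and $j+\delta j\le r/2$. Let $m=\lceil rN^{4/r}\rceil$ if $r\le\ell$, and let $m=16\ell$ if $r>\ell$. In both cases $1+m/r>N^{4/r}$. In the second case this holds because $16^z\le1+15z$ for $z\in[0,1]$. Hence
\[
\frac{B(m,r-j)}{B(m,\delta j)}=\prod_{i=\delta j+1}^{r-j}\Bigl(1+\frac mi\Bigr)\ge\Bigl(1+\frac mr\Bigr)^{r/2}>N^2 .
\]

Put $Z=B(m,r)$. If $r\le\ell$, then $1+m/r\le2N^{4/r}$, and \eqref{eq:binom} gives $Z\le6^rN^4\le N^7$. If $r>\ell$, it gives $Z\le(3(1+T_0/16))^{16\ell}\le T_0^{16\ell}$. In both cases $Z\le N^{64\log(36\delta)}$.

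Let $M$ be the least integer with $B(M,j)\ge Z$. Then $M>m$, since $j<r$. Also $B(M,j)\ge B(m,r-j)>N^2B(m,\delta j)$. By minimality, $B(M,j)=(1+j/M)B(M-1,j)\le NZ$. Finally, \eqref{eq:binom} gives $B(M,r)\le B(M,j)^{8\delta}\le(NZ)^{8\delta}\le Q$.

\medskip\noindent\emph{Case 2: $T>T_0$.}
Here $T>6^8$ and $\delta<T^{1/4}/36$. Also $\log T\le\ell$, since $T\le r\le N$. Put
\[
m=\lceil8\ell/\log T\rceil,\qquad j=\lceil mT^{1/4}\rceil,\qquad M=6m .
\]
Then $m\le9\ell/\log T\le\ell$ and $N^8\le T^m\le N^9$. Moreover $\delta j\le2\delta mT^{1/4}\le mT^{1/2}/18\le r/18$. By \eqref{eq:binom},
\begin{align*}
N^2B(m,\delta j)&\le T^{m/4}\,(3+T^{1/2}/6)^m\le T^{3m/4},\\
B(m,r-j)&>(r/2m)^m\ge(T/2)^m\ge T^{3m/4},\\
B(M,j)&>(j/M)^M\ge(T^{1/4}/6)^{6m}\ge T^{3m/4}.
\end{align*}
Finally $r/M\le(T\log T)/48$, so $B(M,r)\le(T^2)^{6m}\le N^{108}\le Q$.
\end{proof}

We write $m_r,M_r,j_r$ for these integers, and we drop the subscript when $r$ is fixed.

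\subsection{The Hankel matrix and its corner}

Fix $r$ with $4\delta\le r\le d$. Let $v$, $x$ and $h=(h_1,\dots,h_M)$ be vectors of length $n$, and put $w=(x,h_1,\dots,h_M)$. The matrix $\bH_r(v,h,x)$ has a row for each $\alpha\in\N^{M+1}$ with $|\alpha|=j$. It has a column for each $\beta\in\N^{m+1}$ with $|\beta|=r-j$, which we pad with zeros to length $M+1$. Its entries are
\[
\bH_r(v,h,x)_{\alpha,\beta}=(D_w^{\alpha+\beta}f)(v).
\]
Thus it has $B(M,j)\le Q$ rows and $B(m,r-j)\le Q$ columns. Each entry is a polynomial of total degree at most $d$ in $(v,h,x)$.

Write $\alpha+\beta=(r-|\gamma|,\gamma)$ with $\gamma\in\N^M$. By \eqref{eq:taylor},
\begin{equation}\label{eq:entry}
\bH_r(v,h,x)_{\alpha,\beta}=(r-|\gamma|)!\,(D_h^\gamma f)_{v,\,r-|\gamma|}(x).
\end{equation}
We have $\gamma=0$ only for $\alpha=(j,0,\dots,0)$ and $\beta=(r-j,0,\dots,0)$. We call this entry the \emph{corner}; it equals $r!\,f_{v,r}(x)$. Let $\bH_r^\circ$ be the matrix obtained by deleting the row and the column of the corner.

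\begin{lemma}\label{lem:rank}
For all $v,h,x$ over $\cF$, the rank of $\bH_r(v,h,x)$ is smaller than both its number of rows and its number of columns.
\end{lemma}

\begin{proof}
Let $\lambda(z_0,\dots,z_m)=v+\sum_{i=0}^mz_iw_i$. Row $\alpha$ lists the derivatives of order $r-j$ at $z=0$ of $(D_w^\alpha f)\circ\lambda$. Each $D_w^\alpha f$ is a linear combination of partial derivatives of $f$ of order $j$. So the row space lies in a linear image of the space in Definition~\ref{def:app}, and the rank is at most
\[
\APP_f(m+1,j)\le sB(m+1,\delta j)\le s(\delta j+1)B(m,\delta j)\le N^2B(m,\delta j).
\]
Now apply Lemma~\ref{lem:parameters}.
\end{proof}

\begin{lemma}\label{lem:corner}
Regard the coordinates of $v,h,x$ as indeterminates, and let $\rho_r$ be the rank of $\bH_r$ over $\F(v,h,x)$. Then $\bH_r^\circ$ also has rank $\rho_r$.
\end{lemma}

\begin{proof}
Choose values $v,h,x$ over $\cF$ at which $\bH_r$ has rank $\rho_r$. It suffices to find $h'$ such that $\bH_r^\circ(v,h',x)$ has rank $\rho_r$.

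Let $\mathcal A$ be the space of forms of degree $j$ in $z_0,\dots,z_M$. Let $\mathcal B$ be the space of forms of degree $r-j$ in $z_0,\dots,z_m$. In the monomial bases, $\bH_r(v,h,x)$ is the matrix of the bilinear form
\[
\langle p,q\rangle=\bigl((pq)(D_x,D_{h_1},\dots,D_{h_M})\,f\bigr)(v)\qquad(p\in\mathcal A,\ q\in\mathcal B).
\]
By Lemma~\ref{lem:rank}, there are a nonzero $p_0$ in its left kernel and a nonzero $q_0$ in its right kernel. Since these are nonzero forms, we can choose $c\in\cF^M$ with $p_0(1,c_1,\dots,c_M)\ne0$ and $q_0(1,c_1,\dots,c_m)\ne0$.

Put $h_i'=h_i-c_ix$. Then $\bH_r(v,h',x)$ is the matrix of the \emph{same} bilinear form, in the bases given by the monomials in $z_0,\ z_1-c_1z_0,\ z_2-c_2z_0,\dots$. The basis elements other than $z_0^j$ and $z_0^{r-j}$ span the hyperplanes
\[
\mathcal A'=\{p\in\mathcal A:p(1,c_1,\dots,c_M)=0\},\qquad\mathcal B'=\{q\in\mathcal B:q(1,c_1,\dots,c_m)=0\}.
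\]
So $\bH_r^\circ(v,h',x)$ represents the restriction of the form to $\mathcal A'\times\mathcal B'$. We have $\mathcal A=\mathcal A'\oplus\cF p_0$ and $\mathcal B=\mathcal B'\oplus\cF q_0$, where $p_0$ and $q_0$ lie in the kernels. Hence the restriction has rank $\rho_r$.
\end{proof}

\begin{corollary}[The recurrence]\label{cor:recurrence}
Let $K$ be any $\rho_r\times\rho_r$ submatrix of $\bH_r^\circ$. Let $\bp^{\mathsf T}$ be the part of the corner's row that lies in the columns of $K$. Let $\bq$ be the part of the corner's column that lies in the rows of $K$. Then, as polynomials in $(v,h,x)$,
\begin{equation}\label{eq:recurrence}
\det(K)\cdot r!\,f_{v,r}(x)=\bp^{\mathsf T}\,\mathrm{adj}(K)\,\bq .
\end{equation}
\end{corollary}

\begin{proof}
The difference of the two sides is, up to sign, a minor of $\bH_r$ of order $\rho_r+1$.
\end{proof}

If $\rho_r=0$, we read the left side of \eqref{eq:recurrence} as $r!\,f_{v,r}$ and the right side as $0$.

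\section{Reconstructing Polynomials with Bounded Projected Partials}\label{sec:algorithm}

We prove Theorems~\ref{thm:closed} and~\ref{thm:measure} with a single algorithm. It has a parameter $L$ and a dimension bound $\sigma$:
\begin{align*}
&\text{for Theorem~\ref{thm:measure}:}&&L=0,&&\sigma=NQ^{2\delta};\\
&\text{for Theorem~\ref{thm:closed}:}&&L=\lceil\log\delta\rceil+1,&&\sigma=NQ^{2L+1}.
\end{align*}
On a first reading one may take $L=0$. The blocks $\Lambda_\nu$ and the variables $\eps_\nu$ below then disappear.

\subsection{The spaces of Taylor components}

For $r\ge1$, let $\mu(r)$ be the largest integer $\mu\ge0$ with $B(\mu,r)\le Q$. The function $\mu$ is non-increasing and $\mu(1)<Q$. By Lemma~\ref{lem:parameters}, $M_r\le\mu(r)$ for $4\delta\le r\le d$.

Fix vectors $h_0,h_1,\dots,h_{\mu(1)}\in\F^n$, which the algorithm will choose at random. For $y=(y_1,\dots,y_{\mu(1)})$, put
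\[
v(y)=h_0+\sum_{i\ge1}y_ih_i,\qquad\Phi_r(y,x)=f_{v(y),r}(x)=\sum_\eta y^\eta\,\Phi_{r,\eta}(x).
\]
Differentiating in $y_i$ is the same as differentiating $f$ in direction $h_i$. So \eqref{eq:entry} becomes
\begin{equation}\label{eq:entry2}
\bH_r(v(y),h,x)_{\alpha,\beta}=(r-|\gamma|)!\;\partial_y^\gamma\Phi_{r-|\gamma|}(y,x),
\end{equation}
where $h=(h_1,\dots,h_{M_r})$.

Group the indices of $y$ into blocks $\Lambda_\nu=\{i:\mu(2^{\nu+1})<i\le\mu(2^\nu)\}$ for $\nu\ge0$. For an exponent vector $\eta$, let $|\eta|_\nu=\sum_{i\in\Lambda_\nu}\eta_i$. For $r\ge1$ and $u=\lfloor\log r\rfloor$, define
\[
E_r=\bigl\{\eta\;:\;\eta\text{ is supported on }[\mu(2^u)],\ \text{ and }\ |\eta|_\nu\le2^{\nu+1}-r\ \text{ for }u\le\nu<u+L\bigr\}.
\]
This set contains $0$ and is closed under decreasing coordinates.

\begin{definition}
For $4\delta\le r\le d$, let $W_r=\spn\{\Phi_{r,\eta}:\eta\in E_r\}$. For $0\le r<4\delta$, let $W_r$ be the space of all forms of degree $r$ in $x$.
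\end{definition}

Note that $f_{h_0,r}=\Phi_{r,0}\in W_r$ for every $r$.

\begin{lemma}\label{lem:shift}
Let $\eta\in E_r$, let $\gamma$ be supported on $[\mu(r)]$, and suppose $r'=r-|\gamma|\ge1$. Then $\eta+\gamma\in E_{r'}$.
\end{lemma}

\begin{proof}
Let $u=\lfloor\log r\rfloor$ and $u'=\lfloor\log r'\rfloor\le u$. Both $\eta$ and $\gamma$ are supported on $[\mu(2^u)]\subseteq[\mu(2^{u'})]$. Take $\nu$ with $u'\le\nu<u'+L$. If $\nu<u$, then $|\eta+\gamma|_\nu=0\le2^{\nu+1}-r'$. Otherwise $u\le\nu<u+L$, and $|\eta+\gamma|_\nu\le2^{\nu+1}-r+|\gamma|=2^{\nu+1}-r'$.
\end{proof}

\begin{lemma}\label{lem:dimension}
In the setting of either theorem, $\dim W_r\le\sigma$ for all $0\le r\le d$ and every choice of the $h_i$.
\end{lemma}

\begin{proof}
For $r<4\delta$ we have $\dim W_r\le n^r\le Q$. So let $r\ge4\delta$ and $u=\lfloor\log r\rfloor$.

First let $L=0$. Set $y_i=0$ for $i>\mu(2^u)$, and consider the coefficient matrix of $\Phi_r(y,x)$, with rows indexed by monomials in $x$ and columns by monomials in $y$. Its columns span $W_r$. By \eqref{eq:taylor}, its rows are the polynomials $(\partial^\alpha f)(v(y))/\alpha!$ with $|\alpha|=r$. Since $\delta r\le2\delta\cdot2^u$, \eqref{eq:binom} gives
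\[
\dim W_r\le\APP_f(\mu(2^u),r)\le sB(\mu(2^u),\delta r)\le sB(\mu(2^u),2^u)^{2\delta}\le NQ^{2\delta}.
\]

Now let $f$ be $(s,\delta)$-closed and $L=\lceil\log\delta\rceil+1$. By \eqref{eq:taylor} and \eqref{eq:closed}, there are forms $P_{i,\theta}$ such that
\[
\Phi_r(y,x)=\sum_{i=1}^s\ \sum_{|\theta|\le\delta r}\varphi_i(v(y))\,y^\theta\,P_{i,\theta}(x).
\]
The coefficient of $y^\eta$ is a linear combination of those $P_{i,\theta}$ with $\theta\le\eta$ coordinatewise. Hence
\[
\dim W_r\le s\cdot\#\{\theta\in E_r:|\theta|\le\delta r\}.
\]
The set $[\mu(2^u)]$ is the disjoint union of $\Lambda_u,\dots,\Lambda_{u+L-1}$ and $[\mu(2^{u+L})]$. On each $\Lambda_\nu$ there are at most $B(\mu(2^\nu),2^{\nu+1})\le Q^2$ choices for $\theta$. Since $\delta r\le2^{u+L}$, on the last part there are at most $B(\mu(2^{u+L}),2^{u+L})\le Q$ choices. So $\dim W_r\le NQ^{2L+1}$.
\end{proof}

\subsection{Spanning sets with black-box access}

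The individual coefficients $\Phi_{r,\eta}$ may be expensive to evaluate, so we use a different spanning set. Fix $r\ge4\delta$ and $u=\lfloor\log r\rfloor$. Introduce variables $\eps=(\eps_u,\dots,\eps_{u+L-1})$. Call $b=(b_u,\dots,b_{u+L-1})\in\N^L$ \emph{admissible} if $b_\nu\le2^{\nu+1}-r$ for all $\nu$. The monomials $\eps^b$ with $b$ admissible form a basis of the ring
\[
R_r=\F[\eps]\big/\bigl(\eps_\nu^{\,2^{\nu+1}-r+1}:u\le\nu<u+L\bigr).
\]
Since $2^L\le4\delta\le d$, we have $\dim R_r\le(2^{u+L})^L\le N^{2L}$.

Let $y\in\F^{\mu(2^u)}$, padded with zeros. Obtain $y(\eps)$ from $y$ by multiplying the coordinates in $\Lambda_\nu$ by $\eps_\nu$, for each $u\le\nu<u+L$. For admissible $b$, define
\begin{equation}\label{eq:g}
g_{y,b}(x)=\text{the coefficient of $\eps^b$ in }\Phi_r(y(\eps),x)=\sum_{\eta\in E_r:\ |\eta|_\nu=b_\nu\ \forall\nu}y^\eta\,\Phi_{r,\eta}(x)\ \in W_r .
\end{equation}
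When $L=0$ there is a single $b$, and $g_{y,b}=f_{v(y),r}$. Finally, put
\[
\bH_{r,y}(\eps,x)=\bH_r\bigl(v(y(\eps)),h,x\bigr).
\]
The corner of this matrix is $r!\,\Phi_r(y(\eps),x)$.

\begin{lemma}\label{lem:entries}
Let $b$ be admissible.
\begin{enumerate}
\item In any entry of $\bH_{r,y}$ other than the corner, the coefficient of $\eps^b$ lies in $W_{r'}$, where $r'=r-|\gamma|<r$ and $\gamma$ is as in \eqref{eq:entry}.
\item At any given point $x$, the coefficients of $\eps^b$ in all entries of $\bH_{r,y}$ can be computed with $\poly(Q,d^{L+1})$ operations and non-adaptive queries to $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:entry2}, the coefficient in item 1 is a form of degree $r'$. It is a linear combination of forms $\Phi_{r',\eta+\gamma}$ with $\eta\in E_r$, where $\gamma$ is supported on $[M_r]\subseteq[\mu(r)]$. If $r'<4\delta$ there is nothing to prove. Otherwise apply Lemma~\ref{lem:shift}.

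For item 2, consider the polynomial
\[
f\Bigl(v(y(\eps))+t\bigl(x+\textstyle\sum_{i=1}^{M_r}z_ih_i\bigr)\Bigr)
\]
in the variables $\eps,t,z$. The number we want is $(r-|\gamma|)!\,\gamma!$ times its coefficient of $\eps^bt^rz^\gamma$. For fixed $z$, we obtain the coefficient of $\eps^bt^r$ by interpolating on a grid of $(d+1)^{L+1}$ points. That coefficient has degree at most $r$ in $z$, so $B(M_r,r)\le Q$ values of $z$ determine it.
\end{proof}

\subsection{The algorithm}

Let $S\subseteq\F$ have size $30d^2\sigma^2$. For $r\ge4\delta$, put $\kappa_r=d+1+\sum_{\nu=u}^{u+L-1}(2^{\nu+1}-r)$.

\begin{enumerate}
\item \emph{Sampling.} Choose the following independently, with all coordinates uniform in $S$:
\begin{itemize}
\item the vectors $h_0,\dots,h_{\mu(1)}$ and a point $a$, all in $\F^n$;
\item $\sigma$ \emph{test points} in $\F^n$;
\item for each $4\delta\le r\le d$, a list $Y_r$ of $\sigma$ points of $\F^{\mu(2^{\lfloor\log r\rfloor})}$.
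\end{itemize}
For $r\ge4\delta$, let $G_r=\{g_{y,b}:y\in Y_r,\ b\text{ admissible}\}$. For $r<4\delta$, let $G_r$ be the set of monomials of degree $r$.

To \emph{expand} a form $p\in W_r$ means to solve a linear system for a combination of $G_r$ that agrees with $p$ at all test points. The values needed for this come from Lemma~\ref{lem:entries}. If a system has no solution, the algorithm fails.

\item \emph{Low degrees.} Start a circuit with a gate $\hat g$ computing each monomial $g\in G_r$, for $r<4\delta$.

\item \emph{Higher degrees.} For $r=4\delta,\dots,d$ and each $y\in Y_r$, do the following.
\begin{enumerate}
\item Compute the constant matrix $\bH_{r,y}^\circ(0,a)$, and find a nonsingular square submatrix $K_0$ of maximum size. Let $K,\bp,\bq$ be the corresponding parts of $\bH_{r,y}$, as in Corollary~\ref{cor:recurrence}. View their entries as elements of $R_r[x]$.
\item Expand the coefficient of each admissible $\eps^b$ in each entry of $K,\bp,\bq$. Add gates that form the same linear combinations of the existing gates $\hat g$. Call the results $\hat K,\hat\bp,\hat\bq$.
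\item Add gates that compute, coefficient by coefficient in $R_r[x]$,
\begin{equation}\label{eq:series}
\frac1{r!}\;\hat\bp^{\mathsf T}\sum_{i=0}^{\kappa_r-1}\bigl(I-K_0^{-1}\hat K\bigr)^iK_0^{-1}\,\hat\bq .
\end{equation}
Let $\hat g_{y,b}$ be the gate for the coefficient of $\eps^b$. If $K_0$ is empty, this gate is $0$.
\end{enumerate}

\item \emph{Output.} Expand $f_{h_0,r}$ for each $0\le r\le d$, and let $C(x)$ be the sum of the corresponding combinations of the gates $\hat g$. Construct a circuit $C'(x)$ for the part of $C(a+x)$ of degree at most $d$. Output $C'(x-h_0-a)$.
\end{enumerate}

\subsection{Putting it all together}

\begin{lemma}\label{lem:good}
With probability at least $0.9$, all of the following hold.
\begin{enumerate}
\item[(i)] For every $r$, the set $G_r$ spans $W_r$.
\item[(ii)] For every $r$, no nonzero element of $W_r$ vanishes at all test points.
\item[(iii)] For every $r\ge4\delta$ and $y\in Y_r$, the matrix $\bH_{r,y}^\circ(0,a)$ has rank $\rho_r$.
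\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), fix the $h_i$; this fixes the spaces $W_r$. Let $r\ge4\delta$, and reveal the points of $Y_r$ one at a time. Suppose that the forms obtained so far do not span $W_r$. Then some linear functional vanishes on them but not on some $\Phi_{r,\eta}$ with $\eta\in E_r$. Take $b_\nu=|\eta|_\nu$. By \eqref{eq:g}, the value of the functional on $g_{y,b}$ is a nonzero polynomial in $y$ of degree at most $d$. So the next point enlarges the span, except with probability $d/|S|$. By Lemma~\ref{lem:dimension}, (i) fails for a given $r$ with probability at most $\sigma d/|S|$.

Similarly, consider the subspace of $W_r$ that vanishes at the test points revealed so far. If it is nonzero, the next test point makes it smaller, except with probability $d/|S|$. So (ii) fails for a given $r\ge1$ with probability at most $\sigma d/|S|$, and it always holds for $r=0$.

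For (iii), fix $y$ instead, and let the $h_i$ and $a$ be random. By Lemma~\ref{lem:corner}, some minor $\Delta(v,h,x)$ of $\bH_r^\circ$ of order $\rho_r$ is a nonzero polynomial. Its degree is at most $Qd$. Let $y'=y(0)$. The map
\[
(h_0,h_1,\dots,h_{\mu(1)})\mapsto\Bigl(h_0+\sum_iy_i'h_i,\ h_1,\dots,h_{\mu(1)}\Bigr)
\]
is linear and invertible. Hence $\Delta(v(y'),h,a)$ is a nonzero polynomial in the coordinates of the $h_i$ and $a$, and it vanishes with probability at most $Qd/|S|$. The rank at a point never exceeds $\rho_r$.

In total, the probability of failure is at most $d\,(2\sigma d+\sigma Qd)/|S|\le3d^2\sigma^2/|S|=0.1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:closed} and~\ref{thm:measure}]
By Lemma~\ref{lem:closed}, Section~\ref{sec:recurrence} applies in the setting of both theorems. Assume that the events of Lemma~\ref{lem:good} hold. By Lemma~\ref{lem:entries}, each form expanded in Step 3 lies in some $W_{r'}$ with $r'<r$. The forms expanded in Step 4 lie in $W_r$. By (i) every expansion exists, and by (ii) it is an identity of polynomials.

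\medskip\noindent\emph{Correctness.}
Let $\mathfrak m=(x_1-a_1,\dots,x_n-a_n)$. We show by induction on $r$ that
\[
\hat g\equiv g\pmod{\mathfrak m^{d+1}}\qquad\text{for all }g\in G_r.
\]
This is clear for $r<4\delta$. Let $r\ge4\delta$ and $y\in Y_r$, and work in the ring $A=R_r[x]/\mathfrak m^{d+1}R_r[x]$. By induction, $\hat K=K$, $\hat\bp=\bp$ and $\hat\bq=\bq$ in $A$.

The matrix $K$ specializes to $K_0$ at $\eps=0$ and $x=a$. So the entries of $I-K_0^{-1}K$ lie in the ideal generated by $\mathfrak m$ and the $\eps_\nu$. The $\kappa_r$-th power of this ideal is zero in $A$. Therefore $K$ is invertible over $A$, and \eqref{eq:series} equals $\bp^{\mathsf T}K^{-1}\bq/r!$.

By (iii), $K$ has order $\rho_r$. Substitute $v=v(y(\eps))$ and the sampled $h$ into the polynomial identity \eqref{eq:recurrence}, and divide by the unit $\det K$. This gives
\[
\Phi_r(y(\eps),x)=\bp^{\mathsf T}K^{-1}\bq/r!\qquad\text{in }A.
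\]
Comparing coefficients of $\eps^b$ completes the induction.

It follows that $C(x)\equiv\sum_rf_{h_0,r}(x)=f(h_0+x)$ modulo $\mathfrak m^{d+1}$. So $C(a+x)$ and $f(h_0+a+x)$ have the same terms of degree at most $d$. Since $\deg f\le d$, we get $C'(x)=f(h_0+a+x)$, and the output computes $f$.

\medskip\noindent\emph{Running time.}
There are at most $d\sigma$ pairs $(r,y)$, and each matrix has at most $Q^2$ entries. We also have $\dim R_r\le N^{2L}$, $|G_r|\le\sigma N^{2L}$ and $\kappa_r=O(N^2)$. Each evaluation in Lemma~\ref{lem:entries} queries $f$ directly, so its cost does not compound from one level to the next. Hence the running time and the size of the output are $\poly(\sigma,N^L)$. This is $N^{O(\delta^2\log(2\delta))}$ for Theorem~\ref{thm:measure} and $N^{O(\delta\log^2(2\delta))}$ for Theorem~\ref{thm:closed}. The query points depend only on the choices made in Step 1.

Over $\Q$, take $S=\{1,\dots,30d^2\sigma^2\}$. All queries are then integer points whose coordinates have $O(\log\sigma)$ bits. Every computed constant comes from interpolating the answers and then solving one linear system or inverting one matrix. The algorithm never evaluates the circuit it builds. So the bit complexity is polynomial as well.
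\end{proof}

\section{Reconstructing Depth-4 Circuits}

By Theorem~\ref{thm:closed}, it remains to exhibit a suitable space $V$ for each class. Note that the sum of an $(s,\delta)$-closed and an $(s',\delta)$-closed polynomial is $(s+s',\delta)$-closed, since we may add the two spaces.

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
Let $V=\spn\{q_i^e:i\in[k],\ 0\le e\le e_i\}$. It contains $f$ and has dimension at most $k(d+1)$. For $e\ge1$ we have $\partial(q_i^e)=e\,(\partial q_i)\,q_i^{e-1}$ with $\deg\partial q_i<\delta$. So $f$ is $(k(d+1),\delta)$-closed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:depth4}]
For item 1, let $V$ be the span of all $(\partial^\alpha\Gamma)(q_1,\dots,q_t)$, including $\alpha=0$. The chain rule shows that $f$ is $(s,\delta)$-closed. For item 2, let $V$ be the span of the at most $2^t$ sub-products of each of the $k$ products.

For item 3 we use the power series argument of \cite{KuS17}. Fix one summand $T$, and let $q=(q_1,\dots,q_{\tau'})$, with $\tau'\le\tau$, be a transcendence basis of its factors. Then $T$ is algebraic over $\F(q)$. Since the characteristic is zero, there is a polynomial $P(z_0,z)$ with $P(T,q)=0$ and $(\partial P/\partial z_0)(T,q)\ne0$. Choose $c\in\F^n$ at which the latter polynomial does not vanish.

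The formal implicit function theorem gives a power series $\Gamma$ with $\Gamma(0)=T(c)$ and $P(\Gamma(z),q(c)+z)=0$. A simple root lifts uniquely, so
\[
T(c+x)=\Gamma\bigl(q(c+x)-q(c)\bigr).
\]
Let $\Gamma_d$ be the truncation of $\Gamma$ to degree $d$, and put $p(x)=\Gamma_d(q(c+x)-q(c))$. Then $\deg p\le\delta d$, and $T(c+x)$ is the part of $p$ of degree at most $d$. By interpolation, $T(x)$ is a linear combination of $\delta d+1$ polynomials $p(\xi(x-c))$ with $\xi\in\F$. Each of these is a polynomial of degree at most $d$ in $\tau'$ polynomials of degree at most $\delta$. By the argument for item 1, each is $(B(\tau,d),\delta)$-closed. Summing over these polynomials and over the $k$ summands gives the stated $s$.
\end{proof}

\begin{remark}[Dependence on $\delta$]\label{rem:exponent}
The following observation is of the kind made in \cite{KS19,GKS20}. Fix $e\ge1$ and $d\ge\delta$. By depth reduction \cite{Tav15}, a form of degree $d$ with a circuit of size $n^e$ is a sum of $n^{O(ed/\delta)}$ products, each of $O(d/\delta)$ polynomials of degree at most $\delta$. Fischer's identity \cite{Fis94} turns each product into a linear combination of $2^{O(d/\delta)}$ powers.

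Suppose that Theorem~\ref{thm:powers} held with an exponent $c(\delta)=o(\delta)$. Then for every $e$, all such forms could be reconstructed in time $n^{O(ed\,c(\delta)/\delta)}$ for large $n$. Taking $\delta$ large makes the exponent an arbitrarily small fraction of $d$. In this sense, the exponent in Theorem~\ref{thm:powers} cannot be improved by more than a factor $O(\log^2(2\delta))$ without progress on reconstructing unrestricted circuits.
\end{remark}

\end{document}
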